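\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,booktabs}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{subsection}

\title[Automorphic statistics beyond endoscopy]{Statistics of Cohomological Automorphic Representations Beyond Endoscopy}
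\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take the cohomological, conjugate self-dual cuspidal representations of $\GL_N$ over a CM field, and let the level $\mf n$ run through powers of an unramified prime. Langlands functoriality predicts that those with Sato--Tate group $H$ number about $|\mf n|^{b(H)}$, where $b(H)$ is the dimension of a Borel subgroup of $H$. We prove the upper bound with exactly this exponent for every reductive $H$, together with its analogue in the weight aspect. No transfer to or from $H$ is used, so the theorem applies equally to tensor products, spin groups, $E_6$ and $E_7$.

As corollaries, we bound the non-primitive part of the family, bound the number of representations whose Satake parameters lie on a given subvariety, and extend the growth exponent conjectured by Dalal and Gerbelli-Gauthier from the centralizer of an Arthur $\SL_2$ to all of its reductive subgroups.
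\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}

\subsubsection{Sato--Tate groups in families}
An automorphic representation $\pi$ is expected to be a functorial transfer from a smallest group. On the dual side, this group $H_\pi$ should govern the distribution of the Satake parameters of $\pi$. Sorting the spectrum according to $H_\pi$ is the aim of Langlands' program beyond endoscopy \cite{Lan}. Its statistical form asks how many members of a growing family have a given $H_\pi$.

Dalal and Gerbelli-Gauthier \cite{DGG} study the part of this question that endoscopy can see. They sort cohomological representations of unitary groups by the shape of their Arthur parameter, find exact asymptotics for certain shapes, and conjecture the growth rate of all of them. They interpret their Sato--Tate laws through a heuristic \cite[\S1.1.4]{DGG}: the growth exponent should increase with the size of $H_\pi$, so that the largest possible group dominates.

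Shapes do not see most subgroups. A symmetric power, a tensor product, and a lift from $E_7$ can each have a cuspidal parameter, just as a primitive form does. This paper bounds all of these strata.

\subsubsection{The expected growth rate}
A group over a totally real field $F$ with discrete series and dual group $H$ has about $|\mf n|^{\dim H}$ cohomological forms of fixed weight and principal level $\mf n$. Write
\[
b(H)=\tfrac12(\dim H+\operatorname{rank}H)
\]
for the dimension of a Borel subgroup of $H^\circ$. A generic representation accounts for about $|\mf n|^{\dim H-b(H)}$ of the forms. Functoriality therefore predicts about $|\mf n|^{b(H)}$ transfers, whatever the target group is.

\subsubsection{Earlier work}
The equidistribution theorem of Shin--Templier \cite{ST} shows that a measure-zero condition on Satake parameters is rarely satisfied. Endoscopic strata are bounded in \cite{KWY,DGG}, and Chenevier--Renard \cite{CR} sort level-one forms of small rank by Sato--Tate group. As far as we know, the exponent $b(H)$ has been accessible only when the forms can be descended to a group with dual $H$ and counted there.

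Our method belongs instead to the $p$-adic approach to multiplicities of Calegari--Emerton \cite{CE}, Marshall \cite{Mar} and Fu \cite{Fu}. Those works save a power because some Iwasawa module is torsion. Here we need a sharp bound on its dimension.

\subsection{Results}
Let $E/F$ be a CM extension and $p$ a prime unramified in $E$. Fix $\overline\Q_p\cong\C$, a finite list of positive integers $(N_i)_i$, and put $\wh G=\prod_i\GL_{N_i}$. A single factor is the main case. Products are needed for Arthur parameters.

Consider tuples $\Pi=(\Pi_i)_i$ of regular algebraic, conjugate self-dual, cuspidal representations of the groups $\GL_{N_i}(\A_E)$. Such a tuple has a weight $\lambda_\Pi$, which is a highest weight for $\prod_{v|\infty}\wh G$ with $v$ running over places of $F$. Let $\dim\lambda_\Pi$ be the dimension of the corresponding representation. The tuple also has a semisimple Galois representation
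\[
r_\Pi:\Gamma_E\to\wh G(\overline\Q_p),
\]
whose components are de Rham with distinct Hodge--Tate weights \cite[Thm 2.1.1]{BLGGT}.

Fix an open compact $U^p\subset\prod_i\GL_{N_i}(\A_E^{\infty,p})$. For $k,n\ge1$, let $\mc A(k,n)$ be the set of $\Pi$ such that:
\begin{itemize}
\item the entries of $\lambda_\Pi$ have absolute value at most $k$,
\item $\Pi$ has a non-zero vector fixed by $U^p$ and by the principal congruence subgroup of level $p^n$.
\end{itemize}
Put $|\mf n|=p^{n[F:\Q]}$ and $u_0=[F:\Q]\sum_iN_i(N_i-1)/2$. Then $\dim\lambda_\Pi\ll k^{u_0}$, and the two sides are comparable when $\lambda_\Pi$ is at distance $\gg k$ from the walls.

\begin{dfn}
Let $\mc H\subset\wh G\times\Gm$ be a reductive subgroup over $\overline\Q_p$, not necessarily connected, and put $H=\mc H\cap\wh G$. We say that $\Pi$ has \emph{type $\mc H$} if $(r_\Pi,\chi)$ is conjugate into $\mc H$, where $\chi$ is the cyclotomic character.
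\end{dfn}

When $\mc H$ is the Zariski closure of the image, $H$ is the algebraic Sato--Tate group of $\Pi$. It is the unconditional substitute for $H_\pi$.

\begin{thm}\label{main}
For every $\mc H$ and all $k,n\ge1$,
\[
\sum_{\substack{\Pi\in\mc A(k,n)\\ \text{of type }\mc H}}\Bigl(\frac{\dim\lambda_\Pi}{k^{u_0}}\Bigr)^2\ll(kp^n)^{[F:\Q]\,b(H)},
\]
with a constant independent of $k$ and $n$. In particular, in any fixed weight,
\[
\#\{\Pi\text{ of level }p^n\text{ and type }\mc H\}\ll|\mf n|^{b(H)}.
\]
The same bounds hold if we only ask that, for each $w|p$, the semisimplification of $(r_\Pi,\chi)|_{\Gamma_{E_w}}$ be conjugate into $\mc H$.
\end{thm}

A connected reductive $H\subset\GL_N$ arises, up to components, from the group $\mc H=\{(a^{N-1}h,a^{-2}):a\in\Gm,\ h\in H\}$. Here are some exponents, next to that of the whole family.
\begin{center}
\begin{tabular}{c|cccccc}
$H$&$\Sym^{N-1}\SL_2$&$G_2$&$\mathrm{Spin}_7$&$\GL_4\otimes\GL_5$&$E_6$&$E_7$\\ \midrule
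$N$&$N$&7&8&20&27&56\\
$b(H)$&2&8&12&24&42&70\\
$b(\GL_N)$&$N(N+1)/2$&28&36&210&378&1596
\end{tabular}
\end{center}
In the three corollaries below the weight is fixed.

\subsubsection{Corollary: primitive forms}
Let $\wh G=\GL_N$ with $N\ge2$. Call $\Pi$ \emph{primitive} if the Zariski closure of the image of $r_\Pi$ contains $\SL_N$.

\begin{cor}\label{primitive}
The number of non-primitive $\Pi$ of level $p^n$ is $O(|\mf n|^{N(N-1)/2+1})$. The number of non-primitive $\Pi$ with $r_\Pi$ irreducible is $O(|\mf n|^{N(N+2)/4+1})$.
\end{cor}

For large $N$, the second bound is roughly the square root of $|\mf n|^{N(N+1)/2}$.

\subsubsection{Corollary: Satake parameters}
The next statement does not mention Galois representations. Let $\beta(r)$ be the largest value of $b(H)$ over reductive groups of rank at most $r$.

\begin{cor}\label{satake}
Let $Y$ be a closed subvariety of dimension $r$ in the variety of semisimple conjugacy classes of $\GL_N(\C)$. The number of $\Pi$ of level $p^n$ whose Satake parameters lie in $Y$ at almost all places is $O(|\mf n|^{\beta(r)})$.
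\end{cor}

The exponent does not depend on $N$. For $r=1,2,3,6,7$ it is $2,8,12,42,70$. So weak transfers from groups with dual $\SL_2$, $G_2$, $\mathrm{Spin}_7$, $E_6$ or $E_7$ obey the predicted bound.

\subsubsection{Corollary: non-tempered families}
Now take the setting of the exact asymptotics in \cite{DGG}. Thus $E/F$ and the rank-$N$ unitary group $G$ are unramified at all finite places, and the places above $p$ split in $E$. Let $\pi_0$ be a cohomological representation of $G_\infty$. Let $\Delta$ be a shape contributing to $\pi_0$. It consists of parameters $\psi=\bigoplus_i\tau_i[d_i]$ with $\tau_i$ cuspidal of rank $T_i$ and of prescribed infinitesimal character. After fixed character twists, $(\tau_i)_i$ is a tuple as above for $\wh G=\prod_i\GL_{T_i}$, so we may speak of the type of $\psi$.

\begin{cor}\label{nontempered}
Assume the endoscopic classification of \cite{KMSW} for $G$. The space of level-$p^n$ forms with component $\pi_0$ at infinity, shape $\Delta$, and type $\mc H$ has dimension $O_\epsilon(|\mf n|^{R(\Delta,H)+\epsilon})$, where
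\[
R(\Delta,H)=\frac12\Bigl(N^2-\sum_iT_id_i^2\Bigr)+b(H).
\]
\end{cor}

For $H=\prod_i\GL_{T_i}$, the centralizer of the Arthur $\SL_2$, this is the exponent $R_0(\Delta)$ conjectured in \cite[\S9.6]{DGG}. Every $H$ of smaller dimension has a strictly smaller exponent. This gives a quantitative form of the heuristic of \cite[\S1.1.4]{DGG} in these towers.

\subsubsection{Sharpness and conditionality}
Only Corollary \ref{nontempered} uses the endoscopic classification. The other results are unconditional.

We do not prove a lower bound for general $H$, which would require constructing the transfers. Where they are available the bound can be tested: for symmetric powers in every rank, Proposition \ref{sharp} shows that it is sharp up to the constant. We also do not treat levels with a growing set of prime factors.

\subsection{Summary of Argument}
We move the family to a definite unitary group and form its completed homology $M$. This is a module over an Iwasawa algebra and over a Hecke algebra $\T$. Let $u$ be the dimension of the flag variety of the group at $p$. Let $Z\subset\Spec\T[1/p]$ be a component of the closure of the points of type $\mc H$, and put $c=[F:\Q]b(H)$. There are four steps.
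\begin{enumerate}
\item Near a classical point of $Z$, the de Rham locus is cut out by only $c$ equations. The reason is that the obstruction to being de Rham lies in a Borel subalgebra of the monodromy Lie algebra.
\item On the de Rham locus $M$ has an infinitesimal character. This forces it to have dimension at most $u$ there.
\item A principal ideal theorem then shows that a single module of dimension at most $u+c$ surjects onto the duals of all the classical forms on a dense open subset of $Z$. So there are $O(p^{n(u+c)})$ such forms of level $p^n$.
\item Each representation accounts for $\gg p^{nu}$ of these forms.
\end{enumerate}

Step (1) combines Fontaine's almost de Rham theory \cite{Fon}, used as in Breuil--Hellmann--Schraen \cite{BHS}, with a theorem of Liu \cite{Liu}.

In step (2), the interpolation of infinitesimal characters is due to Dospinescu--Pa\v sk\=unas--Schraen \cite{DPS1}, who also showed that it bounds dimensions \cite{DPS2}. The sharp dimension bound for $\GL_2$ is due to Sorgdrager \cite{Sor}, and we follow his idea of taking symbols of central elements in distribution algebras. We know of no reference in higher rank, so we give a proof. Its geometric input is modeled on the isotropy of the global nilpotent cone \cite{Lau,Gin}.

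Step (3) is a version, localized at a point of characteristic zero, of a dimension inequality of Gee--Newton \cite[App.~A]{GN}.

\subsubsection{Outline of the paper}
Sections \ref{siw}, \ref{sinf} and \ref{sdr} supply the local tools for steps (3), (2) and (1). Section \ref{sglobal} sets up completed homology and proves (4). Section \ref{smain} assembles the argument, and Section \ref{scor} derives the corollaries.

\subsection{Notation}
\begin{itemize}
\item $\Gamma_E$ is the absolute Galois group of $E$, and similarly for other fields.
\item $L/\Q_p$ is a sufficiently large finite extension, with integers $\mc O$, uniformizer $\varpi$, and residue field $\F$. We normalize $v_p(p)=1$.
\item A closed point $x$ has maximal ideal $\mf x$ and residue field $L(x)$.
\item A representation is \emph{regular} if, for each embedding, its Hodge--Tate weights are distinct.
\end{itemize}

\section{Modules over Iwasawa Algebras}\label{siw}

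\subsection{Dimension and Growth}\label{ssdim}
Let $\mf a$ be a finite product of matrix algebras $M_N(\mc O')$, where each $\mc O'$ is the ring of integers of an unramified extension of $\Q_p$. Let $d$ be its $\Z_p$-rank, and let $u$ be the sum of $[\mc O':\Z_p]N(N-1)/2$ over the factors. Assume that $L$ splits $\mf a$. Put
\[
K(p^n)=1+p^n\mf a,\qquad K=K(p^2),\qquad \Lambda=\mc O[[K]],\qquad\Lambda_L=\Lambda[1/p].
\]
Choose a basis $e_1,\dots,e_d$ of $\mf a$ and put $y_j=[\exp(p^2e_j)]-1\in\Lambda$. The group $K$ is uniform, and $\gr\F[[K]]=\F[X_1,\dots,X_d]$ with $X_j$ the symbol of $y_j$.

All $\Lambda_L$-modules below are finitely generated. A \emph{lattice} in $M$ is a finitely generated $\Lambda$-submodule $M^\circ$ that spans $M$. Write $E^i(M)=\operatorname{Ext}^i_{\Lambda_L}(M,\Lambda_L)$ and
\[
\dim M=d-\min\{i:E^i(M)\neq0\}.
\]
The ring $\Lambda_L$ is Auslander regular, and we use the following standard facts (see \cite{Ven} and \cite[\S3]{DPS2}).
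\begin{itemize}
\item The dimension of an extension is the larger of the dimensions of its two terms.
\item $M$ has a largest submodule $M_{\le e}$ of dimension at most $e$. The quotient $M_{\le e}/M_{\le e-1}$ embeds functorially in $E^{d-e}E^{d-e}(M)$.
\item $\dim M$ is the dimension of the support of $\gr(M^\circ/\varpi)$ in $\Spec\F[X_1,\dots,X_d]$.
\end{itemize}

Call a finite-dimensional representation of $K$ \emph{$(k,n)$-algebraic} if $K(p^n)$ acts on it by a sum of algebraic representations whose highest weights have entries in $[-k,k]$. Here $k\ge1$ and $n\ge2$.

\begin{lem}\label{growth}
Every $(k,n)$-algebraic quotient $Q$ of $M$ has $\dim_LQ\ll_M(kp^n)^{\dim M}$.
\end{lem}

\begin{proof}
Let $Q^\circ$ be the image of a fixed lattice $M^\circ$. Identify $K(p^n)$ with $\Z_p^d$ through $1+p^n\sum x_je_j$. Multiply a matrix coefficient of $Q^\circ$ by the $k$th power of the product of the norms of the determinants. This does not change it modulo $p$, and turns it into an $\mc O$-valued polynomial in the $x_j$ of degree $O(k)$.

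Choose $p^m\ll k$ larger than this degree. The polynomial is an $\mc O$-combination of products of binomials $\binom{x_j}{a}$ with $a<p^m$, so modulo $\varpi$ it has period $p^m$. Hence $K(p^{n+m})$ acts trivially on $Q^\circ/\varpi$. It follows that $Q^\circ/\varpi$ is killed by the $dp^{n+m}$th power of the maximal ideal of $\F[[K]]$. The Hilbert polynomial of $\gr(M^\circ/\varpi)$ gives the bound.
\end{proof}

\subsection{Cutting by Equations}
Let $R$ be a commutative noetherian $L$-algebra acting on $M$ by $\Lambda_L$-endomorphisms, and let $\mf x\subset R$ be a maximal ideal.

\begin{prop}\label{krull}
Let $I\subset\mf x$ be an ideal such that $IR_{\mf x}$ is generated by $c$ elements and $\dim M/IM\le u$. Then $M=M_{\le u+c}+\mf xM$.
\end{prop}

\begin{proof}
Call a left or right $\Lambda_L$-module $P$ with commuting $R$-action \emph{negligible} if $P=\mf xP$. Polynomial rings over $\Lambda_L$ are noetherian, so the Artin--Rees lemma holds for ideals of $R$ acting on such modules. Hence submodules of negligible modules are negligible. So are quotients and extensions.

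We first show that for any $f=(f_1,\dots,f_m)$ in $\mf x$, with Koszul homology $H_b(f;P)$:
\begin{equation}\label{koszul}
E^a(H_b(f;P))\text{ negligible for all $b$ and all $a\le i+m$}\ \Longrightarrow\ E^i(P)\text{ negligible.}
\end{equation}
Compute $X=R\operatorname{Hom}(P,\Lambda_L)$ with an injective resolution of the bimodule $\Lambda_L$, so that $R$ acts on $X$. Let $X[f_1]$ be the cone of $f_1$ shifted by $-1$. Then $H^i(X)/f_1$ embeds in $H^{i+1}(X[f_1])$. So if the latter is negligible, then so is $H^i(X)$. By iteration it is enough that $H^{i+m}(X[f_1]\cdots[f_m])$ be negligible. This complex is dual to the Koszul complex of $P$, so its $H^{i+m}$ is filtered by subquotients of the $E^a(H_b(f;P))$ with $a+b=i+m$. This proves \eqref{koszul}.

Suppose that $P$ is negligible and $f$ generates $\mf x$. The modules $H_b(f;P)$ are negligible and killed by $\mf x$, so they vanish. Thus \eqref{koszul} shows that each $E^i$ preserves negligibility.

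Now let $f_1,\dots,f_c\in I$ generate $IR_{\mf x}$, and put $H=H_b(f;M)$. The submodule $IH$ is killed by an element outside $\mf x$, so it is negligible. The quotient $H/IH$ is a subquotient of a finite sum of copies of $M$ and is killed by $I$. By Artin--Rees it is a subquotient of a sum of copies of some $M/I^jM$, so its dimension is at most $u$. Therefore $E^a(H)$ is negligible for $a<d-u$.

By \eqref{koszul}, $E^i(M)$ is negligible for $i<d-u-c$, and hence so is $E^iE^i(M)$. The module $M/M_{\le u+c}$ is filtered by submodules of these, so it is negligible.
\end{proof}

\section{Modules with an Infinitesimal Character}\label{sinf}

\subsection{Nilpotent Pencils}
The algebra $\mf a\otimes\overline\F_p$ is a product of matrix algebras. Let $\Fr$ be the map that raises coordinates in the basis $(e_j)$ to the $p$th power.

\begin{lem}\label{pencil}
The variety
\[
C=\{x\in\mf a\otimes\overline\F_p: x+t\Fr(x)\text{ is nilpotent for all }t\in\overline\F_p\}
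\]
has dimension at most $u$.
\end{lem}

\begin{proof}
Let $\kappa\supset\overline\F_p$ be a field and $A\in\mf a_\kappa$ nilpotent. The space $[\mf a_\kappa,A]$ has dimension $o(A)\le2u$ and carries the symplectic form
\[
\omega_A([X,A],[Y,A])=\tr(A[X,Y]).
\]
Choose $g\in\mf a_\kappa^\times$ with $g^{-1}Ag$ strictly upper triangular. For a derivation $\partial$ of $\kappa$, put
\[
\theta_A(\partial)=\tr(A\,\partial g\,g^{-1}).
\]
This does not change if $g$ is multiplied on the right by an upper triangular matrix. By the Bruhat decomposition, any two choices of $g$ differ by a permutation matrix after such changes. So $\theta_A$ does not depend on $g$. If we take $g^{-1}Ag$ in Jordan form, then $\partial A=[\partial g\,g^{-1},A]$, and differentiating gives
\begin{equation}\label{dtheta}
d\theta_A(\partial,\partial')=-\omega_A(\partial A,\partial'A).
\end{equation}

Suppose now that $A+tB$ is nilpotent over $\kappa(t)$. Extend $\partial$ by $\partial t=0$. At each prime of $\kappa[t]$, the Iwasawa decomposition lets us choose $g$ invertible over the local ring. So $\theta_{A+tB}(\partial)$ is a polynomial in $t$, with values $\theta_A(\partial)$ and $\theta_{A+B}(\partial)$ at $t=0$ and $t=1$. It equals $t\,\theta_{B+A/t}(\partial)$, so the same argument at infinity shows that it is $\theta_A(\partial)+t\theta_B(\partial)$. Hence $\theta_{A+B}=\theta_A+\theta_B$. By \eqref{dtheta}, the triples $(\partial A,\partial B,\partial(A+B))$ form an isotropic subspace for $\omega_A\oplus\omega_B\oplus(-\omega_{A+B})$.

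Let $C_1$ be a component of $C$. Take for $\kappa$ the function field of $(\mf a\otimes\overline\F_p)^\times\times C_1$, with generic point $(h,x)$, and put
\[
A=hxh^{-1},\qquad B=h\Fr(x)h^{-1}.
\]
As $\partial$ runs over derivations along the first factor, $\partial B$ fills out $[\mf a_\kappa,B]$. Derivations along $C_1$ kill $B$, and on them $\partial\mapsto\partial A$ is injective. Isotropy therefore gives
\[
o(B)+\dim C_1\le\tfrac12\bigl(o(A)+o(B)+o(A+B)\bigr).
\]
The matrix of $\operatorname{ad}\Fr(x)$ is the entrywise $p$th power of that of $\operatorname{ad}x$, so $o(A)=o(B)$. Thus $\dim C_1\le o(A+B)/2\le u$.
\end{proof}

\subsection{Distribution Algebras}
For rational $0<s<1$, let $D_s$ be the completion of $\Lambda_L$ for
\[
v_s\Bigl(\sum_\alpha a_\alpha y^\alpha\Bigr)=\min_\alpha\bigl(v_p(a_\alpha)+s|\alpha|\bigr).
\]
By \cite[\S4]{SchT}, this is a Banach algebra with
\[
\gr D_s=(\gr L)[X_1,\dots,X_d],\qquad\gr L=\F[\bar\varpi^{\pm1}].
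\]
The limit $D(K)=\varprojlim_{s\to0}D_s$ is the algebra of locally analytic distributions. It contains the enveloping algebra of $\mf g=\mf a\otimes L$, with $p^2e_j=\log(1+y_j)$. Let $Z(\mf g)$ be the center of this enveloping algebra, and put $M_s=D_s\otimes_{\Lambda_L}M$.

\begin{lem}\label{stable}
For all small enough $s$, the module $M_s$ has a filtration compatible with that of $D_s$ such that $\gr M_s\cong\gr L\otimes_\F\gr(M^\circ/\varpi)$.
\end{lem}

\begin{proof}
Take the first three terms of a graded free resolution of $\gr(M^\circ/\varpi)$. They lift to the start of a filtered free resolution of $M^\circ/\varpi$. Since $M^\circ$ is $\mc O$-flat, this lifts further to an exact sequence $P_2\to P_1\to P_0\to M^\circ\to0$ with the $P_j$ finite free over $\Lambda$. In $D_s\otimes P_j$, give a basis vector of degree $e$ the valuation $se$.

Suppose that $a\in\Lambda$ has order at least $e$ modulo $\varpi$ and that $se<v_p(\varpi)$. Then $v_s(a)\ge se$, and the class of $a$ in degree $se$ is the degree-$e$ form of its reduction. There are finitely many matrix entries to consider. So for small $s$, the complex $\gr(D_s\otimes P_\bullet)$ is the original graded complex tensored with $\gr L$. In particular it is exact at $P_1$.

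Consequently, if $x\in D_s\otimes P_1$ has smaller valuation than its image in $D_s\otimes P_0$, we can raise the valuation of $x$ by subtracting a boundary. Valuations are discrete, so $D_s\otimes P_1\to D_s\otimes P_0$ is strict. The quotient filtration on $M_s$ is as required.
\end{proof}

\subsection{The Dimension Bound}

\begin{prop}\label{gk}
Suppose that for each $z\in Z(\mf g)$ there is a monic $q_z\in L[Y]$ such that $q_z(z)$ acts nilpotently on every $M_s$. Then $\dim M\le u$.
\end{prop}

\begin{proof}
The $X_j$ are coordinates on the dual of $\mf a$. We identify this dual with $\mf a$ by the trace form, which is perfect because the $\mc O'$ are unramified. Let $P\in\mc O[X_1,\dots,X_d]$ be a non-leading coefficient of the characteristic polynomial on one factor of $\mf a\otimes\mc O$. Choose $z\in Z(\mf g)$ with top term $P(p^2e_1,\dots,p^2e_d)$.

Take $s=1/(p^m(p-1))$. In the series for $\log(1+y_j)$, exactly the terms of degree $p^m$ and $p^{m+1}$ have minimal valuation. That valuation is $\frac1{p-1}-m$, and the symbol is
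\[
\bar p^{\,-m}\bigl(X_j^{p^m}+\bar p^{\,-1}X_j^{p^{m+1}}\bigr),
\]
where $\bar p\in\gr L$ is the symbol of $p$. The valuation tends to $-\infty$ with $m$. So for large $m$ the lower terms of $q_z(z)$ do not contribute, and its symbol is a unit times a power of
\[
P\bigl(X^{p^m}+\bar p^{\,-1}X^{p^{m+1}}\bigr).
\]

Fix $m$ large enough for all the finitely many $P$ and for Lemma \ref{stable}. The displayed polynomial then acts nilpotently on $\gr L\otimes\gr(M^\circ/\varpi)$. By specializing $\bar\varpi$ we can give $\bar p^{\,-1}$ any non-zero value in $\overline\F_p$. Hence $\Fr^m$ maps the support of $\gr(M^\circ/\varpi)$ into $C$. Lemma \ref{pencil} finishes the proof.
\end{proof}

\section{Equations for the de Rham Locus}\label{sdr}

\subsection{Generic Monodromy}\label{ssgen}
Fix places $w|v|p$ of $E$ and $F$. Let $R$ be a complete local noetherian $\mc O$-algebra with finite residue field that is a domain of characteristic zero. Let $t_i:\Gamma_{E_w}\to R$ be continuous pseudocharacters of dimension $N_i$. If $v$ is inert, assume that
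\begin{equation}\label{polar}
t_i(\sigma g\sigma^{-1})=t_i(g^{-1})\chi(g)^{1-N_i}\qquad(\sigma\in\Gamma_{F_v}\setminus\Gamma_{E_w}).
\end{equation}
Over an algebraic closure $\Omega$ of the fraction field of $R$, each $t_i$ is the trace of a semisimple representation $\rho_i$. Put $\rho=(\rho_i)_i$.

\begin{dfn}
Let $J\subset(\wh G\times\Gm)_\Omega$ be the Zariski closure of the image of $(\rho,\chi)$. It is reductive. Put $b_w(R)=b(J\cap\wh G)$.
\end{dfn}

\begin{lem}\label{spread}
There are a domain $R'\supset R$, finite over $R$, and a non-zero $h\in R$ with the following properties, where $B=R'[1/ph]$.
\begin{enumerate}
\item The matrix entries of $\rho$ are continuous functions with values in a finite $R'$-submodule of $B$.
\item The specialization $\rho_x$ is semisimple at every closed point $x$ of $\Spec B$.
\end{enumerate}
\end{lem}

\begin{proof}
For each $i$, choose $g_1,\dots,g_m$ such that the $\rho_i(g_j)$ are a basis of the $\Omega$-span of the image. This span is a semisimple algebra, so $\delta=\det(t_i(g_jg_l))$ is non-zero. By Cramer's rule,
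\[
\rho_i(g)=\delta^{-1}\sum_jc_j(g)\rho_i(g_j)
\]
with $c_j:\Gamma_{E_w}\to R$ continuous. Choose $R'$ and $h$ so that $\delta$ divides $h$ and the entries of the $\rho_i(g_j)$ lie in $B$. This gives (1). At a closed point, the span of the image still has non-degenerate trace form, which gives (2).
\end{proof}

\begin{lem}\label{generictype}
Suppose that $\mc H$ is defined over $L$. If $(\rho_x,\chi)$ is conjugate into $\mc H$ for a Zariski dense set of closed points $x$ of $\Spec B$, then $b_w(R)\le b(H)$.
\end{lem}

\begin{proof}
The pairs $(g,x)$ such that $(g\rho_xg^{-1},\chi)$ takes values in $\mc H$ form a closed subset of $\wh G\times\Spec B$. Its image in $\Spec B$ is constructible and dense, so it contains the generic point. Thus $J\cap\wh G$ is conjugate into $H_\Omega$.
\end{proof}

\subsection{Counting the Equations}
The next proposition is where the size of $H$ enters the argument.

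\begin{prop}\label{equations}
Let $R'$ and $h$ be as in Lemma \ref{spread}. After replacing $h$ by a non-zero multiple, the following holds. Let $x$ be a closed point of $\Spec B$ at which every $\rho_{i,x}$ is de Rham and regular. Then there is an ideal $I\subset\mf x$ of $B$ such that:
\begin{enumerate}
\item the Sen polynomials of the $\rho_{i,y}$ take finitely many values as $y$ runs over the closed points of $\Spec B/I$,
\item $IB_{\mf x}$ is generated by $[F_v:\Q_p]\,b_w(R)$ elements.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the monodromy Lie algebra.} Let $W$ be the induction of $\bigoplus_i\rho_i$ from $\Gamma_{E_w}$ to $\Gamma_{F_v}$. It is a free $B$-module. Let $\mc J\subset\GL(W)\times\Gm$ be the schematic closure of the image of $\Gamma_{F_v}$, where the second coordinate is $\chi$.

The restriction of $W$ to $\Gamma_{E_w}$ is the sum of the $\rho_i$ and, if $v$ is inert, of the $\rho_i^\sigma$. By \eqref{polar}, $\rho_i^\sigma\cong\rho_i^\vee\chi^{1-N_i}$ over $\Omega$. So the identity component of $\mc J_\Omega$ is isomorphic to $J^\circ$, compatibly with the maps to $\Gm$.

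Enlarge $h$ so that $\mc J$ is a smooth group scheme, $\mc J\to\Gm$ is smooth, and the identity components of the fibers of its kernel are reductive of constant type. Let $\mf j\subset\operatorname{End}(W)$ be the Lie algebra of this kernel. It is a projective $B$-module with an action of $\Gamma_{F_v}$. Every fiber $\mf j_x$ has Borel subalgebras of dimension $b_w(R)$.

Now let $x$ be as in the statement. For each embedding of $F_v$ there is a Hodge--Tate cocharacter of $\mc J_x^\circ$. This group preserves the summands $\rho_{i,x}$ and $\rho_{i,x}^\sigma$, and the cocharacter has distinct weights on each of them. Its centralizer in $\mc J_x^\circ$ is therefore a torus, and its non-negative weight spaces in $\mf j_x$ form a Borel subalgebra. Hence
\begin{equation}\label{filzero}
c_v:=\dim_{L(x)}\Fil^0D_{\mathrm{dR}}(\mf j_x)=[F_v:\Q_p]\,b_w(R).
\end{equation}

\emph{Step 2: the ideal.} By the $p$-adic monodromy theorem \cite{Ber}, $W_x$ is semistable over a finite extension $F_1/F_v$. Let $[a,a']$ contain its Hodge--Tate weights. Call a $\Q_p$-representation of $\Gamma_{F_1}$ \emph{good} if it is semistable with weights in $[a,a']$. Call a finite $\Gamma_{F_1}$-module good if it is a quotient of two stable lattices in a good representation. Good finite modules are closed under subquotients and finite sums. Liu's theorem \cite{Liu} says that a lattice $V_1$ spans a good representation if and only if every $V_1/p^j$ is good.

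By Lemma \ref{spread}, $W$ is spanned by a Galois stable finite $R'$-module $V$. It is profinite and the action on it is continuous. Let $V_0$ be the intersection of the open $\Gamma_{F_1}$-stable subgroups of $V$ with good quotient. By compactness, a finite continuous quotient of $V$ is good exactly when it kills $V_0$. Let $I\subset B$ be generated by the coordinates of the elements of $V_0$.

Let $A$ be an Artinian quotient of $B$. The image of $R'$ in $A$ is finite over $\mc O$, so the image of $V$ in $W_A=W\otimes_BA$ is a lattice. By Liu's theorem,
\begin{equation}\label{goodideal}
W_A\text{ is good}\iff IA=0.
\end{equation}
Taking $A$ to be a field shows that $I\subset\mf x$ and proves (1).

\emph{Step 3: the generators.} We recall Fontaine's theory (\cite{Fon}; see also \cite[\S\S3.1--3.2]{BHS}). On $\Q_p$-representations of $\Gamma_{F_v}$ with integer Sen weights there is a dimension-preserving tensor functor $D=D_{\mathrm{pdR}}$ to filtered $F_v$-vector spaces. It extends $D_{\mathrm{dR}}$, and each $\Fil^jD$ is exact. It carries a nilpotent tensor derivation $\nu$ that preserves the filtration. A representation is de Rham exactly when $\nu$ vanishes on it.

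Let $A=B/\mf x^j$. The functor $P\mapsto\Fil^0D(\mf j\otimes_BP)$ on finite $A$-modules is exact and $A$-linear. So
\[
\mc P=\Fil^0D(\mf j\otimes_BA)
\]
is a free $A$-module whose formation commutes with passing to quotients of $A$. Its rank is $c_v$ by \eqref{filzero}.

By the Tannakian formalism, a tensor derivation lies in the image under $D$ of the Lie algebra of the algebraic monodromy group. Apply this to $W_A\oplus\Q_p(1)$, whose monodromy group over $\Q_p$ lies in $\operatorname{Res}_{A/\Q_p}\mc J_A$. Since $\nu$ vanishes on $\Q_p(1)$ and preserves the filtration, we get $\nu\in\mc P$. Thus, for a quotient $A'$ of $A$, the representation $W_{A'}$ is de Rham exactly when the $c_v$ coordinates of $\nu$ vanish in $A'$.

The representation $W_{A'}$ is a successive extension of copies of $W_x$. If it is de Rham, then the inertia group of $F_1$ acts on its $D_{\mathrm{pst}}$ unipotently and through a finite group, hence trivially. So $W_{A'}$ is de Rham exactly when it is good. By \eqref{goodideal}, the ideal $IA$ is generated by $c_v$ elements.

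For large $j$, Artin--Rees gives $I\cap\mf x^j\subset\mf xI$. Hence $I/\mf xI$ has dimension at most $c_v$ over $L(x)$, and (2) follows from Nakayama's lemma.
\end{proof}

\section{Completed Homology}\label{sglobal}

\subsection{Passing to a Definite Group}\label{ssbc}
Let $S$ be a finite set of finite places of $F$ containing those above $p$, those ramified in $E$, and those where $U^p$ is not the standard maximal compact. Choose a finite place $v_1\notin S$. By weak approximation, there is a totally real quadratic extension $F'/F$ that is ramified at $v_1$ and has $F'\otimes F_v\cong E\otimes F_v$ for all $v\in S$. Put $E'=EF'$. Then:
\begin{itemize}
\item all places above $S$ split in both $E'/E$ and $E'/F'$,
\item $E'/F'$ is unramified at all finite places,
\item $p$ is unramified in $E'$.
\end{itemize}

Let $\Pi'$ be the base change of $\Pi$ to $E'$ \cite{AC}. Above $v_1$, the extension $E'/E$ is ramified and $\Pi$ is not. So each $\Pi'_i$ is cuspidal, and $\Pi\mapsto\Pi'$ is injective. Above $S$, base change leaves the local components unchanged.

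Since $[F':\Q]$ is even, there are definite unitary groups of ranks $N_i$ for $E'/F'$ that are quasisplit at all finite places. Let $G'$ be their product. For each $v|p$, fix a place $w|v$ of $E$. Above each place $v'|v$ of $F'$, choose a place $w'$ of $E'$ that also lies above $w$. Then $F'_{v'}=E'_{w'}=E_w$. These choices identify $G'(F'\otimes\Q_p)$ with $\mf a[1/p]^\times$, where
\[
\mf a=\prod_iM_{N_i}(\mc O_{F'}\otimes\Z_p).
\]
We use the notation of \S\ref{ssdim} for this $\mf a$. Note that $u=2u_0$.

The tuple $\Pi'$ is ramified only at places split over $F'$. By Labesse's descent theorem \cite[Th\'eor\`eme 5.4]{Lab}, it is the base change of an automorphic representation $\pi$ of $G'$. This $\pi$ is spherical at inert places, agrees with $\Pi'$ at split places, and has the same infinitesimal character. So $\pi$ has a vector fixed by a tame level $U'^p$ that does not depend on $\Pi$, and
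\begin{equation}\label{dimsquare}
\dim\pi_\infty=(\dim\lambda_\Pi)^2.
\end{equation}

\subsection{The Hecke Algebra}
Let $\mc C$ be the space of continuous $L$-valued functions on $G'(F')\backslash G'(\A_{F'}^\infty)/U'^p$, and let $M$ be its continuous dual. The group $K$ is torsion free, so it acts freely on this set, with finitely many orbits. Hence the $\mc O$-valued measures form a finite free $\Lambda$-lattice $M^\circ\subset M$. Let $\T\subset\operatorname{End}_\Lambda(M^\circ)$ be the closed $\mc O$-algebra generated by the spherical Hecke operators at split places away from $S$. We use the following known facts.
\begin{enumerate}
\item Over $\overline\Q_p$, the locally algebraic vectors of $\mc C$ are
\[
\bigoplus_\pi(\pi^{\infty,p})^{U'^p}\otimes\pi_p\otimes V_\pi.
\]
Here $\pi$ runs over automorphic representations with multiplicity, and $V_\pi$ is the algebraic representation attached to $\pi_\infty$ \cite[\S3.2]{Eme}.
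\item $\T$ is a finite product of complete local noetherian rings. It carries continuous pseudocharacters $t_i:\Gamma_{E'}\to\T$ that interpolate the Galois representations attached to these $\pi$ \cite{Che,Gue}. The Hodge--Tate weights of the latter are the entries of the highest weight of $V_\pi$, up to a fixed sign and shift.
\item The coefficients of the Sen polynomials of the $t_i|_{\Gamma_{E'_{w'}}}$ are analytic functions on the rigid generic fiber $\mf X$ of $\operatorname{Spf}\T$. For families of representations this is Sen's theorem \cite{Sen}, and for pseudocharacters it is a special case of \cite{PQ}.
\end{enumerate}

By (2), (3) and the Harish-Chandra isomorphism, there is a homomorphism
\[
\zeta:Z(\mf g)\to\mc O(\mf X)
\]
whose value at the point attached to $\pi$ is the infinitesimal character of $V_\pi^\vee$. Each $\zeta(z)$ is a polynomial in the coefficients of the Sen polynomials.

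Let $\mf m$ be the radical of $\T$. The space $\mf X$ is the union of the affinoids with algebras $A_j=\T[\mf m^j/p]^\wedge[1/p]$, and these are flat over $\T[1/p]$. The following is the density argument of \cite{DPS1}.

\begin{lem}\label{center}
For each $s$, the action of $\T$ on $M_s$ extends continuously to $A_j$ for large $j$. Each $z\in Z(\mf g)$ acts on $M_s$ as $\zeta(z)$.
\end{lem}

\begin{proof}
The ring $\T$ acts by matrices over $\Lambda$, and some power of $\mf m$ acts by matrices over the maximal ideal of $\Lambda$. So $\mf m^j$ acts on $M_s$ with norm at most $|p|$ for large $j$. This gives the extension, compatibly in $s$.

Thus $z-\zeta(z)$ is an endomorphism of the free module $D(K)\otimes M$. By (1) and the definition of $\zeta$, its image annihilates every locally algebraic vector of $\mc C$. Locally algebraic functions are dense in the locally analytic functions on $K$, so $z-\zeta(z)=0$.
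\end{proof}

\subsection{The Contribution of One Representation}

\begin{lem}\label{whittaker}
Let $\pi$ be an irreducible generic representation of $\GL_N(E_w)$, and let $q$ be the size of the residue field. If $n\ge1$ and $\pi$ has a non-zero vector fixed by the principal congruence subgroup $K_n$ of level $p^n$, then
\[
\dim\pi^{K_n}\ge q^{nN(N-1)/2}\prod_{j=1}^{N-1}(1-q^{-j}).
\]
\end{lem}

\begin{proof}
Let $U$ be the upper unipotent group and $\bar B$ the lower Borel subgroup. Take an additive character that is trivial on $p^n\mc O_{E_w}$ but not on $p^{n-1}\mc O_{E_w}$. Let $\psi$ be the resulting generic character of $U$, and $\ell$ a Whittaker functional for $\psi$.

By the Iwasawa decomposition, $\ell(a\xi)\ne0$ for some $\xi\in\pi^{K_n}$ and some diagonal $a$. Then $\psi$ is trivial on $a(U\cap K_n)a^{-1}$, so $|a_j/a_{j+1}|\le1$ for all $j$. Hence $a\xi$ is fixed by $\bar B\cap K_n$. Its average over $U\cap K_n$ is fixed by $K_n$ and has the same value under $\ell$. So the representation $\pi^{K_n}$ of $\GL_N(\mc O_{E_w}/p^n)$ has a non-zero $(U,\psi)$-functional.

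We show by induction that the bound holds for every representation of the mirabolic group $P_N(\mc O_{E_w}/p^n)$ with such a functional. Decompose it under the unipotent radical $(\mc O_{E_w}/p^n)^{N-1}$. The $\psi$-eigenspace is a representation of $P_{N-1}(\mc O_{E_w}/p^n)$ with the same property. The orbit of this character under $\GL_{N-1}(\mc O_{E_w}/p^n)$ has $q^{n(N-1)}(1-q^{1-N})$ elements, and their eigenspaces all have the same dimension.
\end{proof}

For a closed point $x$ of $\Spec\T[1/p]$, let $\mc C_x(k,n)$ be the largest $(k,n)$-algebraic subrepresentation of $\mc C[\mf x]$. It is finite dimensional, and it vanishes for all but finitely many $x$. Local components of cuspidal representations of $\GL_N$ are generic. So (1), Lemma \ref{whittaker} and \eqref{dimsquare} give the following. For any set $\mc F$ of tuples, with associated set $\Sigma$ of closed points, and for $n\ge2$,
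\begin{equation}\label{lower}
p^{nu}\sum_{\Pi\in\mc F\cap\mc A(k,n)}(\dim\lambda_\Pi)^2\ll\sum_{x\in\Sigma}\dim_L\mc C_x(k,n).
\end{equation}

\section{Level- and Weight-Aspect Bounds}\label{smain}

\subsection{Setup}
Fix $\mc F\subset\bigcup_{k,n}\mc A(k,n)$, with its set $\Sigma$ of closed points. Call a quotient domain $R$ of $\T$ an \emph{$\mc F$-family} if it has characteristic zero and $\Sigma\cap\Spec R[1/p]$ is dense in $\Spec R[1/p]$.

At points of $\Sigma$, the Galois representations come from $E$ and are conjugate self-dual there. So the restrictions of $t_i$ at the chosen places $w'$ above $w$ all define one pseudocharacter of $\Gamma_{E_w}$, and it satisfies \eqref{polar} if $v$ is inert. By density, the same is true over any $\mc F$-family $R$. Thus $b_w(R)$ is defined.

\subsection{The Full Bound}

\begin{thm}\label{general}
Suppose that $\sum_{v|p}[F_v:\Q_p]\,b_w(R)\le c$ for every $\mc F$-family $R$. Then
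\[
\sum_{\Pi\in\mc F\cap\mc A(k,n)}\Bigl(\frac{\dim\lambda_\Pi}{k^{u_0}}\Bigr)^2\ll(kp^n)^c.
\]
\end{thm}

\begin{proof}
We may assume $n\ge2$. By \eqref{lower}, it is enough to prove that
\begin{equation}\label{claim}
\sum_{x\in\Sigma\cap Z}\dim_L\mc C_x(k,n)\ll_Z(kp^n)^{u+c}
\end{equation}
for every closed $Z\subset\Spec\T[1/p]$. We use noetherian induction. Replacing $Z$ by the components of the closure of $\Sigma\cap Z$, we may assume that $Z=\Spec R[1/p]$ for an $\mc F$-family $R$.

Choose $R'$, $h$ and $B$ so that Proposition \ref{equations} holds for all $v|p$ at once. The induction hypothesis covers the points where $h$ vanishes. For each other $x\in\Sigma\cap Z$, choose a closed point $x'$ of $\Spec B$ above it. Put
\[
M'=M\otimes_\T R',\qquad M''=M'_{\le u+c}.
\]
These are finitely generated over $\Lambda_L$ and do not depend on $x$, $k$ or $n$. We claim that, for each such $x'$,
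\begin{equation}\label{surj}
M'=M''+\mf x'M'.
\end{equation}

For each $w$, the representation $\rho_{x'}$ is the semisimplification of a de Rham representation with regular components. Let $I\subset R'[1/p]$ be the contraction of the sum over $v|p$ of the ideals from Proposition \ref{equations}. It is generated by $c$ elements locally at $x'$, and $h$ is not a zero divisor in $R'[1/p]/I$.

Let $z\in Z(\mf g)$. By Proposition \ref{equations}(1), there is a monic $q_z$ such that $h\,q_z(\zeta(z))$ vanishes at every closed point of $\Spec R'[1/p]/I$. This function is therefore nilpotent in each affinoid algebra $A_j\otimes_\T R'[1/p]/I$. By flatness, $h$ is not a zero divisor in that algebra, so $q_z(\zeta(z))$ is nilpotent there. By Lemma \ref{center}, $q_z(z)$ acts nilpotently on every $(M'/IM')_s$. Proposition \ref{gk} gives $\dim M'/IM'\le u$, and Proposition \ref{krull} gives \eqref{surj}.

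Now fix $k$ and $n$. The module $M$ surjects onto the dual of $\bigoplus_x\mc C_x(k,n)$, where $x$ runs over the points of $\Sigma\cap Z$ with $h(x)\ne0$. So $M'$ surjects onto the $(k,n)$-algebraic representation
\[
Q=\bigoplus_x\mc C_x(k,n)^\vee\otimes_{L(x)}L(x').
\]
The cokernel of $M''\to Q$ is killed by a finite product of the ideals $\mf x'$. By \eqref{surj}, multiplying it by any one of them leaves it unchanged. Hence the cokernel is zero. Lemma \ref{growth} for $M''$ gives $\dim_LQ\ll(kp^n)^{u+c}$, which proves \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Enlarge $L$ so that $\mc H$ is defined over it. Let $\mc F$ be the set of tuples satisfying the local condition in the last sentence of the theorem. It contains every tuple of type $\mc H$. Indeed, projecting the Zariski closure of a local image onto a Levi factor gives the semisimplification and stays inside $\mc H$.

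If $R$ is an $\mc F$-family, the points of $\Spec B$ above $\Sigma$ are dense. So Lemmas \ref{spread} and \ref{generictype} give $b_w(R)\le b(H)$ for all $w$. Apply Theorem \ref{general} with $c=[F:\Q]\,b(H)$.
\end{proof}

\section{Examples and Corollaries}\label{scor}

\subsection{Example: Symmetric Powers}
Let $F=\Q$ and $N\ge2$, and let $U^p$ be the standard maximal compact. Take
\[
\mc H=\{(\Sym^{N-1}g,\det g^{-1}):g\in\GL_2\},
\]
so that $b(H)=2$.

\begin{prop}\label{sharp}
The number of $\Pi$ of weight zero, level $p^n$ and type $\mc H$ is $\asymp p^{2n}$ as $n\to\infty$.
\end{prop}

\begin{proof}
The upper bound is Theorem \ref{main}. There are $\gg p^{2n}$ newforms $f$ of weight two on $\Gamma_0(p^{2n})$, and $O(p^n)$ of them have CM. For the others, $\Sym^{N-1}f$ is cuspidal automorphic by Newton--Thorne \cite{NT}. Its base change $\Pi$ to $E$ is cuspidal, of weight zero and type $\mc H$, and unramified away from $p$.

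The local group $K_0(p^{2n})$ contains a conjugate of the principal congruence subgroup of level $p^n$. So $f$ has depth at most $n-1$ at $p$. The local Langlands correspondence preserves depth \cite{ABPS}, so $\Pi$ also has depth at most $n-1$. Hence it has level $p^n$.

Finally, $\Pi$ determines the projective representation of $\Gamma_E$ attached to $f$. This determines the representation itself up to a quadratic twist unramified away from $p$. So $f\mapsto\Pi$ has bounded fibers.
\end{proof}

\subsection{Primitive Forms}

\begin{proof}[Proof of Corollary \ref{primitive}]
Let $\mc G$ be the identity component of the Zariski closure of the image of $r_\Pi$, and $D$ its derived group. The group $\mc G$ contains a cocharacter with distinct weights. So its centralizer $T$ is a torus, namely the center of a Levi subgroup $\mc M$ on whose blocks $D$ acts irreducibly. There are finitely many pairs $(\mc M,D)$ up to conjugacy.

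The image of $r_\Pi$ lies in the normalizer of $DT$, and this normalizer has identity component $DT$. We apply Theorem \ref{main} to its product with $\Gm$. It remains to bound $b(DT)$ when $D\ne\SL_N$.

Suppose first that $\mc M\ne\GL_N$. Then
\[
b(DT)\le b(\GL_{N-1}\times\GL_1)=N(N-1)/2+1.
\]
If in addition $r_\Pi$ is irreducible, the blocks of $\mc M$ have equal size, and $b(DT)\le N(N+2)/4$.

Suppose next that $\mc M=\GL_N$, so that $b(DT)=b(D)+1$. If $D$ is not simple, it lies in a tensor product of two groups $\SL_a$ with $a\le N/2$. If $D$ is simple, it acts with weights of multiplicity one. By \cite[Thm 4.6.3]{How}, up to automorphisms the representation is one of:
\begin{itemize}
\item a symmetric or exterior power for $\SL_a$,
\item a standard representation of a symplectic or orthogonal group,
\item a spin or half-spin representation,
\item a representation of $\mathrm{Sp}_6$, $G_2$, $E_6$ or $E_7$ of dimension $14$, $7$, $27$ or $56$.
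\end{itemize}
In every case with $D\neq\SL_N$ we have $b(D)\le N(N+2)/4$. For $N\ge4$ this is at most $N(N-1)/2$. For $N\le3$ the only case is $D=\mathrm{SO}_3$, where $b(DT)=3$.
\end{proof}

\subsection{Satake Parameters}

\begin{proof}[Proof of Corollary \ref{satake}]
Let $\mc F$ be the family in question. Transport $Y$ to $\overline\Q_p$ and enlarge $L$ so that it is defined over $L$. Put
\[
Y'=\{(a^{N-1}y,a^{-2}):y\in Y,\ a\in\Gm\}.
\]
This is a closed subvariety of dimension $r+1$ in the variety of semisimple classes of $\GL_N\times\Gm$.

Let $\Pi\in\mc F$. The class of $(r_\Pi(g),\chi(g))$ lies in $Y'$ for almost all Frobenius elements $g$, hence for all $g$ by Chebotarev. By density, the same holds for the generic representation $\rho$ of any $\mc F$-family $R$. It then holds for every element of the group $J$ of \S\ref{ssgen}. So $J$ has rank at most $r+1$. Since $J$ surjects onto $\Gm$, the group $J\cap\GL_N$ has rank at most $r$. Thus $b_w(R)\le\beta(r)$, and Theorem \ref{general} applies.
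\end{proof}

\subsection{Non-tempered Families}

\begin{proof}[Proof of Corollary \ref{nontempered}]
The infinitesimal character of $\tau_i$ is regular, with entries in $\frac{N-d_i}2+\Z$. So there is a fixed conjugate self-dual Hecke character $\xi_i$ such that $\Pi_i=\tau_i\otimes\xi_i$ is regular algebraic, of a weight depending only on $\Delta$.

If $\psi$ contributes at level $p^n$, then each $\tau_i$ is unramified away from $p$ and has depth at most $n-1$ above $p$. By Theorem \ref{main}, there are $O(|\mf n|^{b(H)})$ contributing parameters of type $\mc H$.

Local packets are singletons at split places, and have at most one spherical member at the other finite places \cite[\S\S6.1--6.2]{DGG}. By the multiplicity formula, one parameter therefore contributes
\[
\ll\prod_{v|p}\dim\pi_{\psi_v}^{K_n}.
\]
Dalal--Gerbelli-Gauthier--Marshall \cite{DGGM} show that
\[
\dim\pi^{K_n}\ll_\epsilon q_v^{n(d_{GK}(\pi)+\epsilon)}
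\]
uniformly over irreducible representations $\pi$ of $\GL_N(F_v)$, where $d_{GK}$ is the Gelfand--Kirillov dimension. The Speh representation $\tau_{i,v}[d_i]$ has $d_{GK}=\frac12d_i^2T_i(T_i-1)$ \cite[\S9.6]{DGG}. Parabolic induction adds $\frac12(N^2-\sum_iT_i^2d_i^2)$. Hence
\[
d_{GK}(\pi_{\psi_v})=\frac12\Bigl(N^2-\sum_iT_id_i^2\Bigr),
\]
and multiplying the two bounds gives the result.
\end{proof}

For example, consider the odd GSK families of \cite[\S11.4]{DGG} when the main term is non-zero and $T_1\ge2$. They grow like $|\mf n|^{R_0(\Delta)}$. By Corollary \ref{nontempered} and the proof of Corollary \ref{primitive}, the forms of dominant shape whose block $\tau_1$ is not primitive make up a proportion $O_\epsilon(|\mf n|^{1-T_1+\epsilon})$ of the family.

\end{document}
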